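\documentclass[reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}\newcommand{\la}{\lambda}\newcommand{\ls}{\lesssim}
\newcommand{\cO}{\mathcal O}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cU}{\mathcal U}\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}\newcommand{\cW}{\mathcal W}
\newcommand{\El}{E^{\mathrm l}}\newcommand{\Eh}{E^{\mathrm h}}\newcommand{\Ee}{E^{\mathrm e}}
\newcommand{\Gl}{G^{\mathrm l}}\newcommand{\ga}{g_{\mathrm a}}
\newcommand{\lo}{\mathrm{lo}}\newcommand{\hi}{\mathrm{hi}}
\newcommand{\jb}[1]{\langle #1\rangle}
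\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}}

\begin{document}
\title[Failure of Landau damping in one dimension]{Failure of Landau Damping in Every Sobolev Space for the One-Dimensional Vlasov--Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that nonlinear Landau damping is false in finite regularity for the Vlasov--Poisson system on $\T\times\R$. In any weighted Sobolev space, there are positive data arbitrarily close to the Maxwellian whose electric field converges to a nonzero travelling wave. The distribution converges weakly to a BGK wave. A finite echo cascade first creates a neutral mode. This mode carries a wave whose separatrix shrinks slowly, which keeps the filaments left by the cascade from being trapped or folded. An iteration based on the beating of fast beams then produces an exact global solution.
\end{abstract}
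\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A collisionless plasma dissipates nothing, yet the electric field of a small disturbance of a stable equilibrium is expected to die out by phase mixing. Nonlinear echoes work against this decay. They are known to amplify high derivatives of the solution. The physical question is whether they can prevent the field itself from decaying.

We consider the Vlasov--Poisson system with a neutralizing background,
\begin{equation}\label{VP}
\pa_tf+v\pa_xf+E\pa_vf=0,\qquad \pa_xE=\int_\R f\,dv-1,\qquad \int_\T E\,dx=0,
\end{equation}
on $\T\times\R$, where $\T=\R/2\pi\Z$. Its travelling waves with $E\ne0$ are called BGK waves \cite{BGK}.

\underline{Damping and regularity.}
Mouhot and Villani \cite{MV} proved that $E(t)\to0$ for small analytic perturbations of Penrose-stable equilibria. The result now holds down to the class Gevrey-3 \cite{BMM,GNR,IPWW}. At the other end of the scale, Lin and Zeng \cite{LZ} found BGK waves in every $H^s$ neighborhood of a homogeneous equilibrium when $s<\frac32$. For $s>\frac32$ they proved that a small neighborhood of a stable equilibrium contains no invariant structure with nonzero field, and they suggested that damping might be expected there. To our knowledge, the published literature leaves this question open for every $s>\frac32$.

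\underline{Echo constructions.}
Bedrossian \cite{B} constructed arbitrarily long finite echo chains in Sobolev spaces. Zillinger \cite{Z} analyzed such chains for the equation linearized at a wave. Luo \cite{L1} combined infinitely many cascades into a solution whose profile diverges in $H^{1000}$; the field of that solution still decays. With weak collisions of frequency $\nu$, Luo \cite{L2} and Zhao and Zi \cite{ZZ} obtained norm inflation from Sobolev data of size $\nu^{1/3}$, up to logarithms. The solutions of \cite{L2}, which is the starting point of this work, eventually relax. None of these results gives a field that survives for all time.

\underline{The present work.}
We construct such a field in the setting of \cite{LZ}, from data that are small in an arbitrarily high Sobolev norm.

\subsection{Main results}
\begin{thm}\label{T1}
Let $\mu\ge0$ be a Schwartz function with $\int\mu=1$, for instance the Maxwellian. Let $N\ge2$ and $\varepsilon>0$. There is a positive global classical solution of \eqref{VP} with
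\begin{equation}\label{small}
\sum_{i+j\le N}\big\|\jb v^N\pa_x^i\pa_v^j(f(0)-\mu)\big\|_{L^\infty}<\varepsilon,
\end{equation}
and there are a speed $u_*$ and a nonconstant $\phi_\infty\in C^{N+1}(\T)$, such that
\begin{equation}\label{limit}
\|E(t,\cdot+u_*t)+\phi_\infty'\|_{C^N}=O(t^{-N})\qquad\text{as }t\to\infty.
\end{equation}
Moreover, $f(t,x+u_*t,v+u_*)$ converges weakly-$*$ in $L^\infty$ to a stationary solution of \eqref{VP} with potential $\phi_\infty$. In particular, $\lim_{t\to\infty}\|E(t)\|_{L^2}>0$.
\end{thm}

\begin{rmk}
Multiplying $f$ by Gaussians in the other velocities gives the same conclusion near the Maxwellian on $\T^d\times\R^d$ for every $d$. There is no conflict with \cite{LZ}, because the solution leaves every small $H^s$ neighborhood of $\mu$.
\end{rmk}
\begin{rmk}
The data depend on $N$ and are specially chosen, and the limiting wave is much smaller than $\varepsilon$. We make no claim about generic data or about Gevrey classes.
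\end{rmk}

\subsection{Notations and conventions}
\subsubsection{Transport by a given field}
A \emph{field} is a function $E(t,x)$ with zero mean in $x$ that vanishes for small and negative $t$. It need not be self-consistent. We set $\cD=\pa_t+v\pa_x+E\pa_v$ and write $\rho[g,E]$ for the density of the solution of $\cD f=0$, $f(0)=g$. The characteristics, lifted to $\R$, are $X(t;z,v)$, and $J=\pa_vX$. The \emph{profile} is $F(t,z,v)=f(t,z+tv,v)$, and its density satisfies $\hat\rho_F(t,k)=\hat F(t,k,kt)$. Statements about densities concern only the modes $k\ne0$. We often use that the $L^1$ error of an approximate solution of $\cD f=0$ is at most the time integral of the $L^1$ norm of its residual.

We fix an even cutoff $\zeta$, equal to $1$ on $[-1,1]$, supported in $[-2,2]$, and nonincreasing on $[0,\infty)$. Its $2\pi$-periodization is $\chi$.

\subsubsection{Parameters}
Put $q=N+20$, $\kappa=10q$, $\beta=1/(1000\kappa)$ and $\delta=\beta/(100\kappa)$. For an odd integer $L$, let
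\[
\la_0=L^{B_0},\quad K=\la_0^{B_1},\quad \alpha=K^{-N-1},\quad T=K^{N+4},\quad \gamma=T^{-10},\quad p=\kappa B .
\]
The large integers $B_0,B_1,B$ are chosen in this order and depend only on $N$. We then choose a number of derivatives $M$, and finally $L$.

Implicit constants may depend on everything chosen before $L$ and on the order of differentiation. They do not depend on $L$ or on the scale $\la\ge\la_0$ used below. In $\la^C$, the exponent may depend on $N,B_0,B_1$, but \emph{not on $B$}. In $L^C$, $D^C$ and $t_i^C$, it is absolute.

A quantity is \emph{negligible} if it is $O(L^{-n})$ for any prescribed $n$. From Section~\ref{s4} on, this means $O(\la^{-n})$. Only finitely many values of $n$ are needed, so the proof uses finitely many derivatives of the function $\psi$ introduced in Section~\ref{s3}. We take $M$ larger than that number plus two.

\subsubsection{The unperturbed data}
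We work in a frame moving with a large speed $u_*$. Cut off $\mu(\cdot+u_*)$ near $v=0$, add a small positive function, and normalize the mass. This gives a smooth $\bar g>0$ of mass one which equals a constant $c_0$ on $[-3,3]$, satisfies $\bar g\gtrsim\jb v^{-q}$, and is a symbol of order $-q$. We can arrange that $\bar g(\cdot-u_*)$ is within $\varepsilon/2$ of $\mu$ in the norm \eqref{small}. The function $\bar g$ does not depend on $L$. Set
\[
g_0=\bar g+\ga,\qquad \ga(z,v)=\alpha\,\chi(Lz)\,\zeta(v)\sin Kz .
\]
The solution will start at time $1$, where $\ga(x-v,v)$ is $O(K^{-1})$ in $C^N$. The term $\ga$ has zero mass and vanishes in the \emph{gap} $|z-\pi|\le1/L$.

\subsection{Main idea of the proof}
We prescribe the field and adjust the field and the data until Poisson's equation holds. No stability property of the solution is needed.

\subsubsection{A neutral mode}
Suppose that a homogeneous state $\bar F$ is constant near $v=0$. Its density responds to a slowly varying potential $\phi$ through the moments
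\begin{equation}\label{mom}
m_n(\bar F)=\int\bar F'(v)\,v^{-n}\,dv,\qquad n\ge1,
\end{equation}
with leading term $m_1\phi$. If $m_1=1$ and many further moments vanish, then $A(t)\cos x$ is almost self-consistent for \emph{any} slowly varying $A$. A bump of height and width $1/T$ can achieve this. The use of such bumps to obtain undamped waves goes back to \cite{HD,LZ}. They are not small in $H^N$, so we produce ours by an echo cascade on $\ga$, in the spirit of \cite{B,L1,L2}.

\subsubsection{A shrinking separatrix}
After the cascade, the filaments of $\ga$ still cross the velocity of the wave. If they were folded, they would emit echoes that we could not control. We therefore stretch the gap until it covers the island of trapped particles, and let the amplitude of the wave decrease convexly to a positive limit. The filaments then leave along the unstable manifold of the hyperbolic point. A Riccati inequality, as in the classical theory of conjugate points \cite{H}, shows that they never fold.

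\subsubsection{Removing the error}
Errors of high time frequency are cancelled by adding fast particles to the data. The other errors are cancelled by the beating of fast waves, which we compute by ponderomotive averaging \cite{GM}. Cancelling an error by the mean of a quadratic oscillation is the idea of Nash's iteration; see \cite{DS}. A stationary error remains, and Schauder's theorem removes it.

\subsection{Organization of the paper}
Section~\ref{s2} constructs the cascade. Section~\ref{s3} introduces the wave and studies its characteristics. Section~\ref{s4} locates the times and wave numbers at which errors can occur. Section~\ref{s5} contains the correction step, and Section~\ref{s6} proves Theorem~\ref{T1}. Appendix~\ref{sA} bounds derivatives of characteristics.

\section{The echo cascade}\label{s2}
This section produces a state with prescribed moments. For a function of $(z,v)$, we define $m_n$ by applying \eqref{mom} to its mean in $z$, taking the finite part at $v=0$.

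\begin{prop}\label{echo}
Let $m\in[\frac12,\frac32]$ and $P\ge1$. For large $L$ there is a smooth field $\Ee$, supported in $2\le t\le T$ and continuous in $m$, with the following properties.
\begin{enumerate}
\item We have $|\pa_t^j\pa_x^l\Ee|\ls K^l$, $\int\|\Ee\|_\infty dt\ls T^{-1}$ and $\int t\|\Ee\|_\infty dt\ls L^{-3}$. For $l\ge1$, we have $\int t\|\pa_x^l\Ee\|_\infty dt\ls L^{-2}K^{l-1}$.
\item For $t\ge\frac12$, the Fourier coefficients of $\rho[g_0,\Ee]-\pa_x\Ee$ are $O(L^{-P})$.
\item Up to $O(L^{-P})$ in $L^1$, the profile at time $T$ is $F^\lo+F^\hi$. Both terms satisfy $|\pa_z^i\pa_v^jF|\ls T^{i+2j}\jb v^{-4}$. Moreover,
\[
F^\lo=c_0\ \text{ for }|v|\le T^{-2},\qquad m_n(F^\lo)=m\,\mathbf 1_{n=1}+O(L^{-P})\ \text{ for }1\le n\le P .
\]
The term $F^\hi$ has only modes $|k|\ge K/4$, and is $O(L^{-P})$ on $\{|z-\pi|\le0.9/L,\ |v|\le2\}$.
\end{enumerate}
\end{prop}

\begin{proof}
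We improve an approximate solution finitely many times, gaining a factor $L^{-1}$ each time. All functions have spatial period $2\pi/L$, so every nonzero mode has $|k|\ge L$.

\step{Step 1: Function classes.}
Put $t_*=LT/K$, $\Gamma=t\pa_t-v\pa_v$ and
\[
\mathsf w(k,\eta)=\jb{k/K}\,\jb{\operatorname{dist}(k,K\Z)/L}\,\jb{\eta/T}.
\]
For a profile $F$ and a function $E(t,x)$, we write $F=\cO(a)$ and $E=\cO(a)$ if, for all $i,j$, respectively
\[
\sum_k\int\mathsf w(k,\eta)^j\sup_t\big|\widehat{\jb v^4\Gamma^iF}\big|\,d\eta\ls a,\qquad
\sum_k\int\mathsf w(k,kt)^j\big|(t\pa_t)^i\hat E(t,k)\big|\,dt\ls a .
\]
Such a function is \emph{low} if the bounds persist with $\jb{k/L}\mathsf w$ in place of $\mathsf w$. It is \emph{high} if it has only modes $|k|\ge K/3$. Let $P_\lo$ be a smooth cutoff to $|k|\le K/2$, equal to $1$ for $|k|\le K/3$, and let $P_\hi=1-P_\lo$.

The profile solves $F=g_0+\cB(E)F$, where
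\[
\cB(E)F(t)=-\int_0^tE(s,z+sv)(\pa_v-s\pa_z)F(s)\,ds .
\]
The weight is submultiplicative up to a constant, and $\Gamma\cB(E)F=\cB((t\pa_t+2)E)F+\cB(E)\Gamma F$. On $F$, the derivative $\pa_v$ costs $T$, and $\pa_z$ costs $K$, or $L$ if $F$ is low. On $E$, the factor $|k|s$ costs $T$. Hence, for $E=\cO(a)$ and $F=\cO(b)$,
\begin{equation}\label{bil}
\cB(E)F=\begin{cases}\cO(LTab)&\text{on }[0,2t_*],\\ \cO(Tab)&\text{if $E$ is high or $F$ is low,}\end{cases}
\qquad \cB(E)\bar g=\cO(a),\qquad \pa_x\rho_F=\cO(b).
\end{equation}

We use fields $E=\El+\Eh$, with
\begin{equation}\label{ans}
\El=\cO(L^{-2}T^{-1})\ \text{low},\qquad \Eh=\cO(K^{-3}T^{-1})\ \text{high}.
\end{equation}
Both vanish for $t\le cT/K$, for some constant $c>0$. Also, $\Eh$ vanishes for $t\ge t_*$ and $\El$ for $t\ge T$. These conditions imply (1).

Let $F^0=\ga+\cB(\El)F^0$ and $G=F-\bar g-F^0$. Then $G$ solves the first equation below, and we define $\Gl$ by the second:
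\[
G=\cB(\El)(\bar g+G)+\cB(\Eh)F,\qquad \Gl=\cB(\El)(\bar g+\Gl)+P_\lo\cB(\Eh)F .
\]
By \eqref{bil}, each term of the corresponding Neumann series gains $L^{-1}$. The remainder of a truncated series solves a transport equation whose flow has polynomially bounded derivatives, by (1). It is therefore negligible. Recalling $\alpha T=K^3$, we obtain
\[
F^0=\ga+\cO(\alpha/L),\quad G=\cO(T^{-1})\quad\text{on }[0,2t_*],\qquad \Gl=\cO(T^{-1})\ \text{low, for all times}.
\]
On $[0,2t_*]$, the difference $\Gl-P_\lo G$ is negligible, because all these functions are negligible for $K/4\le|k|\le3K/4$.

The same series control variations. Let $a\ls T^{-1}$. A high variation $\delta\Eh=\cO(aK^{-3})$ gives
\begin{equation}\label{varh}
\delta G=\cB(\delta\Eh)\ga+\cO(a/L),\qquad \delta\Gl=P_\lo\cB(\delta\Eh)\ga+\cO(a/L).
\end{equation}
A low variation $\delta\El=\cO(aL^{-2})$ gives $\delta F^0=\cO(aK^3/L)$, and hence
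\begin{equation}\label{varl}
\delta G=\cO(a/L),\qquad \delta\Gl=\cO(a/L).
\end{equation}

\step{Step 2: Two negligible densities.}
We claim that $F^0$ has negligible density for $t\ge\frac12$. So does the transport of $P_\hi F(t_*)$ by $\El$, for $t\ge t_*$. In either case, let $(Z,Y)$ be the profile coordinates, at the starting time, of the characteristic through $(t,x,v)$. By \eqref{ans},
\[
\pa_vZ=-t(1+O(L^{-2})),\qquad |\pa_v^jZ|\ls t(Lt)^{j-1},\qquad |\pa_v^j(Y-v)|\ls L^{-2}T^{-1}(Lt)^j .
\]
Up to negligible terms, the distribution is a superposition of waves $e^{i(kZ+\eta Y)}$ with $|k|\ge K/3$ and $|\eta|\ls\min(L^{1/2}T,L^{-1/2}|k|t)$. Cut off $v$ at a large power of $L$. Each integration by parts in $v$ then gains $L/K$, which proves the claim. For $t\ge cT/K$, we may also insert the factor $\zeta(Tv/L^2)$ and still gain $L^{-2}$.

\step{Step 3: The errors and their localization.}
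For $0\le j\le4P$ and $1\le n\le P$, set
\begin{align*}
R^{\mathrm h}&=\zeta(2t/t_*)\,(P_\hi\rho_G-\pa_x\Eh),& \mathsf t_j(z)&=T^{-j}\pa_v^j\Gl(T,z,0),\\
R^{\mathrm l}&=\zeta(2t/T)\,(\rho_{\Gl}-\pa_x\El),& \mathsf c_n&=T^{-n}\big(m_n(\bar g+\Gl(T))-m\mathbf 1_{n=1}\big).
\end{align*}
The time cutoffs act where $|k|t\gtrsim LT$, so they discard negligible terms. We say that the errors have \emph{size $a$} if $\pa_xR^{\mathrm h}=\cO(a)$, $\pa_xR^{\mathrm l}=\cO(a)$ is low, $|\pa_z^i\mathsf t_j|\ls aL^i$ and $|\mathsf c_n|\ls a$. For $E=0$ they have size $T^{-1}$.

Let $I_r=\{x:\operatorname{dist}(Lx,2\pi\Z)\le r\}$. Suppose that $\Eh$ is negligible, with all derivatives, outside $I_r$. We claim that $R^{\mathrm h}$ and the $\mathsf t_j$ are negligible outside $I_{r'}$, for any fixed $r'>r$.

Particles with $|v|\ls L^2/T$ move by $O(L^3/K)\ll1/L$ before time $t_*$. For such velocities, $G$ is therefore negligible outside $I_{r'}$. The kernel of $P_\lo$ has width $1/K$. The later flow moves $z$ by $O(L^{-3})$ and $v$ by $O(L^{-2}/T)$. This proves the claim for $\mathsf t_j$.

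For $R^{\mathrm h}$, Step 2 leaves only $P_\hi M_\varphi$ to consider, where $M_\varphi=\int\varphi f\,dv$ and $\varphi=1-\zeta(Tv/L^2)$. Outside $I_r$, up to negligible terms,
\[
\pa_xM_\varphi=-\pa_tM_{\varphi/v}+\El M_{(\varphi/v)'}.
\]
We iterate this identity. Since $|\Gamma^if|\ls\jb v^{-4}$, each $\pa_t$ costs $1/t\ls K/T$. Each division by $v$ and each derivative of $\varphi$ costs $T/L^2$. Finally, $|\pa_x^l(t\pa_t)^i\El|\ls L^{l-2}K/T^2$. Thus $|\pa_x^nM_\varphi|\ls(K/L^2)^n$ outside $I_r$ for all $n$, and $P_\hi M_\varphi$ is negligible outside $I_{r'}$.

\step{Step 4: The correction.}
Suppose that the errors have size $a$ and that $\frac12\le r<1$. In Fourier variables, the Taylor coefficients at $v=0$ are integrals against multiples of $\eta^j$, and the moments are integrals against multiples of $\eta^n\operatorname{sgn}\eta$. These functions are linearly independent on $1<|\eta|<2$. Choose a real dual family $\varphi_j,\tilde\varphi_n$ whose Fourier transforms are smooth and compactly supported in that set. Choose a periodic $\chi_1$ of mean one, supported in $[-\frac12,\frac12]+2\pi\Z$. Define
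\[
\Sigma_1=-P_\lo\Big(\sum_j\mathsf t_j(z)\varphi_j(Tv)+\chi_1(Lz)\sum_n\mathsf c_n\tilde\varphi_n(Tv)\Big),\qquad
\hat\Sigma_2(k,kt)=-\hat R^{\mathrm h}(t,k),
\]
and
\[
\hat d(k+K\operatorname{sgn}\eta,\eta)=\frac2{\alpha K}\big(\hat\Sigma_1+\hat\Sigma_2\big)(k,\eta).
\]
Then $\hat d$ is supported where $k\eta>0$, $|k|\ge K/2$ and $|\eta|\gtrsim T$. Consequently
\[
d=\int_0^\infty s\,\delta\Eh(s,z+sv)\,ds\quad\text{for the field}\quad
\delta\Eh(t,x)=\frac{|D_x|}{2\pi t}\int d(x-tv,v)\,dv .
\]
This field is high, is $\cO(aK^{-3})$, and is supported in $c'T/K\le t\le t_*$.

The function $\Sigma_2$ is a multiple of $|D_z|\int R^{\mathrm h}(t,z+tv)\,dt$. Integration by parts in $t$ shows that it is negligible for $|v|\ge L^2/T$, as is $\Sigma_1$. By Step 3 and the formulas above, $d$ and $\delta\Eh$ are negligible outside a slightly larger $I_{r'}$. In particular, $\chi(Lz)\zeta(v)d-d$ is negligible.

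Let $d_t$ be the integral for $d$, stopped at time $t$. Then
\[
\cB(\delta\Eh)\ga(t)=\alpha K\chi(Lz)\zeta(v)\,d_t\cos Kz+\cO(a/L).
\]
For $t\ge t_*$, the low part of the main term is $\Sigma_1$. Its density at $(t,k)$, for $K/3\le k\le LK$, involves $\hat d_t$ near $(k\pm K,kt)$. These frequencies are delivered by $\delta\Eh$ at the times $kt/(k\pm K)$. The first lies before $t$. The second, if it carries any amplitude, lies after $t$. The relative separation is $\gtrsim1/L$, which is much larger than the spreading caused by $\chi(Lz)\zeta(v)$. Negative $k$ are symmetric, and $|k|>LK$ is negligible. So the high part of this density is $-R^{\mathrm h}$, up to negligible terms.

Also $\pa_x^2\delta\Eh=\cO(a/K)$. By \eqref{varh}, the errors $R^{\mathrm h},\mathsf t_j,\mathsf c_n$ now have size $a/L$, while $R^{\mathrm l}$ still has size $a$. Finally, put $\pa_x\delta\El=R^{\mathrm l}$. Since $|k|\ge L$, we have $\delta\El=\cO(aL^{-2})$. By \eqref{varl}, all errors then have size $a/L$.

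\step{Step 5: Conclusion.}
Repeat Step 4 a fixed large number of times, with increments of $r$ so small that $r<1$ throughout. Together with Step 2, this gives (2). Set $F^\lo=\bar g+(1-\zeta(T^2v))\Gl(T)$. Taylor's formula of order $4P$ shows that this cutoff changes the function in $L^1$, and its first $P$ moments, by $O(L^{-P})$.

The rest of the profile is the transport of $P_\hi F(t_*)$. Its phases $kZ+\eta Y$ have $z$-derivative $k(1+o(1))$, and each further $z$-derivative costs $L$. Its modes $|k|<K/4$ are therefore negligible, and we remove them to define $F^\hi$. The full profile equals $c_0$ on $\{|z-\pi|\le0.9/L,\ |v|\le2\}$, by (1). There $\Gl$ is negligible, since $G(t_*)$ vanishes on a larger set. This proves (3).
\end{proof}

\section{The slowly shrinking wave}\label{s3}
We now add a wave, long after the cascade has ended. From here on we use the variables given by the symmetry
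\[
f\mapsto\gamma^{-1}f(t/\gamma,x,\gamma v),\qquad E\mapsto\gamma^{-2}E(t/\gamma,x),
\]
and keep all names. The initial time becomes $\gamma$, and $\Ee$ is supported in $[2\gamma,T^{-9}]$. The function $F^\lo$ equals $c_0$ for $|v|\le T^8$, and $v$-derivatives of $F^\lo$ and $F^\hi$ cost $T^{-8}$. The moment $m_n$ is multiplied by $\gamma^{n-1}$. We have $g_0=c_0$ outside
\[
\cU=\{|z-\pi|\ge1/(2L)\}\cup\{|v|\ge T^{10}\}.
\]

Let $\mathcal K$ be the set of pairs $(\psi,m)$, where $m\in[\frac12,\frac32]$ and $\psi$ is even, has only modes $|k|\ge2$, and satisfies $\|\psi\|_{H^M}\le c_1$. Here $c_1$ is a small absolute constant. All estimates are uniform on $\mathcal K$. Put $\Phi=\cos x+\psi$, $A(t)=1+(1+t)^{-p}$, and
\begin{gather*}
A_0=\frac{(1-\zeta(L^{C_1}t))\,\zeta(2Lt)}{8t^2},\qquad A_1=(1-\zeta(Lt))A\qquad(t>0),\\
\phi^{\mathrm w}=A_0(t)\cos x+A_1(t)\Phi(x),\qquad E_0=\Ee-\pa_x\phi^{\mathrm w},
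\end{gather*}
where $C_1$ is a large absolute constant. The term $A_0$ stretches the gap.

A pair $(g,E)$ is \emph{admissible of size $\la\ge\la_0$} if the following hold.
\begin{enumerate}
\item[(A1)] $g=c_0$ outside $\cU$, and $|\pa_z^i\pa_v^jg|\ls\la^{C(1+i)+j}\jb v^{-q}$.
\item[(A2)] $E-E_0$ is supported in $\gamma/4\le t\le\la$, $|\pa_t(E-E_0)|\le1$, and
\[
|\pa_x^l(E-E_0)|\ls(\la_0+t)^{-p/5}(\la/t)^{(l-1)_+}.
\]
\item[(A3)] On $|v|\le10$ there are changes of variables $\Theta_t$, with $\|\Theta_t-\mathrm{id}\|_{C^2}\ls(\la_0+t)^{-p/5}$, which transform the characteristic system of $E$ into that of $E_0$ plus a vector field of $C^1$ norm $\ls(\la_0+t)^{-p-5}$.
\end{enumerate}

The next lemma is the geometric core of the proof. It says that characteristics from $\cU$ have no conjugate points, and that almost all of them end up untrapped.

\begin{lem}\label{lam}
Let $E$ satisfy (A2) and (A3), or let $E=-\pa_x\phi^{\mathrm w}$. For $(z,v)\in\cU$, we have $J(t)>0$ for all $t>0$. There is a release time $\tau(z,v)\in[1,\infty]$ with the following properties.
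\begin{enumerate}
\item $|\dot J|\ls(1+t^{-1})J$ and $J\gtrsim L^{-C}\min(t,1)$. For $s\le t$,
\[
J(s)/s\ls L^C\jb t\,\jb{\min(\tau,t)}^p\,J(t)/t .
\]
\item For $t\ge1$, the set $\{\tau>t\}$ has measure $\ls L^Ce^{-t/3}$.
\item $|X(t)-X(1)|<3$ for $1\le t\le\tau$, and $|X(t)-X(1)|\ge4$ for $t\ge\tau+C'$.
\item For $t\ge C'\tau^{10}$, the energy $H_\infty=\frac12\dot X^2+\Phi(X)-\Phi(0)$ satisfies
\[
H_\infty\gtrsim\tau^{-p-1},\qquad \dot X\,\pa_vH_\infty\gtrsim\tau^{-p}t^{-2}\jb{\dot X}^2J .
\]
\end{enumerate}
Here $C'$ is a constant independent of $L$.
\end{lem}

\begin{proof}
Write $(x,v)$ for the current point of the characteristic, and $\sigma=\dot J/J$.

\step{Step 1: Times $t\le2/L$.}
The function $Q=t\sigma$ starts at $1$ and solves $t\dot Q=Q-Q^2+t^2\pa_xE$. We have $\int t\|\pa_x\Ee\|_\infty dt\ls L^{-2}$, and $t^2|\pa_xE|\le\frac18+o(1)$ outside the support of $\Ee$. Hence $\frac12\le Q\le2$, and $J/t$ varies by a factor at most $L^C$.

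We claim that, at time $2/L$, either $|v|\ge10$ or $\operatorname{dist}(x,2\pi\Z)\le L^{-1/2}$. Suppose not, and follow the characteristic backward from $t=1/L$ in the variable $s=-\log t$. The field $E-E_0$ affects this part of the motion by only $L^C\la_0^{-p/5}$, so we may omit it. Then
\[
x''+x'=t^2A_0\sin x,\qquad x'=O(1/L)\text{ initially}.
\]
While $t^2A_0$ increases from $0$ to $\frac18$, the distance from $x$ to $2\pi\Z$ stays $\gtrsim L^{-1/2}$. The energy $\frac12x'^2-t^2A_0(1-\cos x)$ therefore falls below $-c/L$.

After that we have a damped pendulum below its saddle level. Near that level, the dissipation per unit time is at least a constant times the distance of the energy from the level. Below it, the convergence to $x=\pi$ is exponential. If $C_1$ is large, then $|x-\pi|+|x'|\ls L^{-2}$, modulo $2\pi$, at $t=L^{-C_1}$. The profile coordinate $x-tv$ equals $x+x'$. By Proposition~\ref{echo}(1), the characteristic started at $|z-\pi|\ls L^{-2}$ with speed $\ls T^9$. That point is not in $\cU$, which proves the claim.

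\step{Step 2: A Riccati inequality.}
For $t\ge2/L$, put $w=\Phi(0)-\Phi\ge0$, $W=-A(t)w(x)$, and
\[
H=\tfrac12v^2+W,\qquad y=v^2\sigma+vW_x-W_t .
\]
Under the force $-W_x$ we have $\dot\sigma=-\sigma^2-W_{xx}$, and a direct computation gives
\begin{equation}\label{Hy}
\dot H=|\dot A|\,w,\qquad \dot y=-(v\sigma+W_x)^2+\ddot A\,w .
\end{equation}
Note that $v\sigma+W_x=(y+W_t)/v$. If $H>0$, then $v^2\ge2Aw$. Since $\dot A^2\le A\ddot A$, this gives $W_t^2/v^2\le\ddot Aw$.

Now add a vector field of $C^1$ norm $\nu(t)$. If $H>0$ and $0\le y\le v^2$, then $\sigma$ is bounded and
\begin{equation}\label{ric}
\dot y\ge-\frac{y^2}{v^2}-|\dot A|\,y-O(\nu\jb v^2).
\end{equation}
If $H>0$ and $y\ge0$, then $\sigma\ge-W_x/v\ge-O(1)$, and
\begin{equation}\label{Jv}
\frac d{dt}\log\frac J{|v|}\ge-O\big(\nu(1+|\sigma|+|v|^{-1})\big).
\end{equation}
The upper bound $\sigma\ls1+1/t$ follows from the equation for $\sigma$.

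\step{Step 3: Particles that are not slow.}
Let $v_1$ be a small constant, fixed in Step 4. Suppose that the speed $\bar v$ at time $2/L$ is at least $v_1$, and set $\tau=1$. By Step 1, $H\ge\bar v^2/4$ and $y\ge\bar v^2$ at that time. By (A2), we may take $\nu\ls(\la_0+t)^{-p/5}$. Then \eqref{Hy} gives $H\sim v^2\sim\bar v^2$ for all later times. For small $c$, the function $c\bar v^2e^{A(t)}(1+t)^{-2}$ is a lower barrier for \eqref{ric}. Together with \eqref{Jv}, this proves the lemma for these particles.

\step{Step 4: Slow particles.}
Otherwise, after a translation by $2\pi\Z$, we have $|x|\le L^{-1/2}$ and $|v|\le v_1$ at time $2/L$. We pass to the coordinates of (A3), in which $\nu\ls(\la_0+t)^{-p-5}$. There $J$ and $\sigma$ denote the first component and the slope of the variation. By \eqref{Hy}, the particle stays in $|v|\le10$.

Let $\tau$ be the first time at which $|x|=1$. It is as large as we like if $v_1$ is small. On $|x|\le1$ we have $w''\ge\frac12$, so $\sigma\ge\frac12$, and $J\gtrsim L^{-C}e^{t/3}$ until time $\tau$.

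Let $u=\operatorname{sgn}(x)\sqrt{2Aw}$. This function is smooth on $|x|\le1$, with $u_x\ge\frac12$ and $uu_x=-W_x$. Up to $O(\nu)$, for $1\le t\le\tau$,
\begin{align*}
\tfrac d{dt}(v-u)&=-u_x(v-u)-u_t,\\
\tfrac d{dt}(\sigma-u_x)&=-(\sigma+u_x)(\sigma-u_x)-u_{xx}(v-u)-u_{xt}.
\end{align*}
Hence $v-u$, $\sigma-u_x$ and $v\sigma+W_x$ are all $O(t^{-p-1})$. Integrating $\dot x=u+O(t^{-p-1})$ backward from $\tau$ gives $|x|+|v|\ls\tau^{-p-1}$ at time $\tau/2$. So $H$ and $y$ are $O(\tau^{-2p-2})$ at that time. The particle spends a time $\gtrsim1$ in $\frac12\le|x|\le1$. Integrating \eqref{Hy} over $[\tau/2,\tau]$, we find, for small $v_1$,
\[
H(\tau)\gtrsim\tau^{-p-1},\qquad y(\tau)\gtrsim\tau^{-p-2}.
\]
Since $\int_\tau^\infty\nu\,dt\ll\tau^{-p-1}$, the bound on $H$ persists for all $t\ge\tau$.

Let $y_*=c\,e^{A(t)}\tau^{-p}t^{-2}$. Then $\dot y_*=-(2/t+|\dot A|)y_*$. Moreover $y_*/v^2\ls c/t$ and $\nu/y_*\ll1/t$. So, for small $c$, $y_*$ is a lower barrier for \eqref{ric} on $[\tau,\infty)$.

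Now \eqref{Jv} gives $J>0$ and (1). After release the velocity keeps its sign and $v^2\ge2w$, which gives (3). Undoing $\Theta_t$ and replacing $A$ by $1$ changes $H$ and $y$ by $O(t^{-p/5})$, which gives (4).

For (2), fix $z$ with $|z-\pi|\ge1/(2L)$. Then $X(t)$ is increasing in the initial velocity. On $\{\tau>t\}$, we have $J\gtrsim L^{-C}e^{t/3}$ and $|X(t)-z|\ls1+\int_0^{2/L}s\|E\|_\infty ds\ls\log L$. The measure bound follows.
\end{proof}

For a function $\cG$ on the range of $\Phi$, put $r=\Phi''+\cG\circ\Phi$ and $r_1=\frac1\pi\int_\T r\cos x\,dx$. The \emph{defect} of $(g,E,\cG)$ is
\begin{equation}\label{defect}
R=\rho[g,E]-\pa_xE-A_0(t)\,r_1\cos x-A_1(t)\,r(x).
\end{equation}
The last two terms form an artificial external charge, which is removed in Section~\ref{s6}.

\begin{prop}\label{first}
Let $\cG_0(s)=ms$. If $P$ is large, the defect of $(g_0,E_0,\cG_0)$ satisfies $|\hat R(t,k)|\le\la_0^{-p}$ for $\gamma/2\le t\le\la_0^2$.
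\end{prop}
\begin{proof}
For $t\le L^{-C_1}$ this is Proposition~\ref{echo}(2). Afterwards, $R=\rho-m\phi^{\mathrm w}$. By Proposition~\ref{echo}(3), we may compute $\rho$ by transporting $F^\lo+F^\hi$ with the field $E=-\pa_x\phi^{\mathrm w}$.

\step{The term $F^\lo$.}
We look for approximate invariants
\[
Y=v+\sum_{n\ge1}v^{-n}y_n(t,x),\qquad Z=x-tv+\sum_{n\ge1}v^{-n}z_n(t,x).
\]
The equations $\cD Y=\cD Z=0$ become $\pa_xy_1=-E$, $\pa_xz_1=tE$, and
\[
\pa_xy_{n+1}=-\pa_ty_n+(n-1)Ey_{n-1},
\]
with the same recursion for $z_n$. We choose the mean of $y_n$, zero for small $t$, so that the right side has mean zero, and likewise for $z_n$. The coefficients of order $n$ are $O(\la_0^{5n})=O(T^n)$. They are only used for $|v|\gtrsim T^8$. After truncation at high order, $F^\lo(Z,Y)$, extended by $c_0$, differs negligibly in $L^1$ from the true solution.

A mode $k\ne0$ of $F^\lo$ has negligible density. Indeed $\pa_vZ\sim-t$ with $t\ge L^{-C_1}$, while further $v$-derivatives cost $T^{-8}$. For the mean $\bar F$, invert the series: $v=Y-y_1/Y-\sum_{n\ge2}\tilde y_nY^{-n}$, with $\tilde y_n=O(T^n)$. Then, modulo functions of $t$ and an error which is small for large $P$,
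\[
\int\bar F(Y)\,dv=-\int\bar F'(Y)\,v\,dY=m_1y_1+\sum_{2\le n\le P}m_n\tilde y_n .
\]
Since $y_1-\phi^{\mathrm w}$ depends only on $t$, this equals $m\phi^{\mathrm w}$ to the required accuracy.

\step{The term $F^\hi$.}
Cut off $F^\hi$ smoothly to $\cU$, and to $|v|$ less than a large power of $L$. Let $\tau_0=(\log\la_0)^2$. If $t\ge\tau_0$, multiply also by
\begin{equation}\label{cut}
\zeta_1\big(X(\tau_0)-X(1)\big),\qquad \zeta_1=0\text{ on }[-3,3],\quad \zeta_1=1\text{ outside }[-4,4].
\end{equation}
By Lemma~\ref{lam}(2) and (3), this last factor removes a negligible mass and leaves only points with $\tau\le\tau_0$. By Lemma~\ref{lam}(1), Lemma~\ref{A}(2) applies with $D=\la_0^3$.

The density at $x$ is a sum of polynomially many integrals $\int F^\hi(z,v)\,\pa_xv\,dz$, with the cutoffs inserted. Here $v=v(z,x)$ solves $X(t;z,v)\in x+2\pi\Z$. Expand $F^\hi$ in modes $|k|\ge K/4$. Each integration by parts in $z$ gains $D^C/K$. This is at most $1/L$ if $B_1$ is large, so the density is negligible.
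\end{proof}

\section{Localization of the defect}\label{s4}
For an admissible pair of size $\la$, the density is almost stationary once $|k|t$ slightly exceeds $\la$. The iteration needs the loss in this statement to be as small as $\la^\delta$.

\begin{prop}\label{apriori}
Let $(g,E)$ be admissible of size $\la$, and let $f$ be the transport of $g$. For $0\le t\le\la^3$,
\begin{equation}\label{BV}
\|\nabla_{x,v}f(t)\|_{L^1}\ls\la^C .
\end{equation}
There is a function $\cG$ on the range of $\Phi$, with $|\cG^{(j)}|\ls\la^C$ for all $j\ge1$, such that
\begin{equation}\label{stat}
\big|\hat\rho[g,E](t,k)-\widehat{\cG\circ\Phi}(k)\big|\ls\la^{-p+C}\qquad\text{if }|k|t\ge\la^{1+\delta},\ t\le\la^3 .
\end{equation}
\end{prop}

\begin{proof}
\step{Step 1: Proof of \eqref{BV}.}
The second Jacobi field satisfies $\frac d{dt}(\pa_zX/J)=-J^{-2}$. By Lemma~\ref{lam}(1), the differential of the flow is $\ls\la^C(1+J)$ on $\cU$, which contains the support of $\nabla g$. Since $J>0$, its integral over a unit interval of velocities is an increment of $X$, and hence is $O(\la^C)$. Summing over these intervals with (A1) gives \eqref{BV}.

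\step{Step 2: Reductions.}
By \eqref{BV}, it suffices to treat $|k|\le\la^p$. Also by \eqref{BV}, replacing $E$ by $-\Phi'$ for $t\ge\la$ changes $f$ by $O(\la^{-p+C})$ in $L^1$.

Next we subtract $c_0\zeta(v/\la^{2p})$ from $g$, so that the data are supported in $\cU$. If $E=-\pa_x\phi$, the transport of $\zeta(v/\la^{2p})$ is approximated by $(1+\phi v^{-1}\pa_v)\zeta(v/\la^{2p})$, with $L^1$ error $O(\la^{-2p+C})$. So the subtraction changes the nonzero modes of the density by $O(\la^{-2p+C})$.

For $t\ge\tau_0:=(\log\la)^2$ we also insert the cutoff \eqref{cut}, at negligible cost. Call the resulting data $g_1$. We must estimate $\iint g_1e^{-ikX(t)}\,dz\,dv$.

Let $t_1=\la^{\delta/C_3}$ and $t_2=t_1^{C_2}$, where $1\ll C_2\ll C_3$ are absolute constants. We choose $B_0$ so that the factors $L^C$ in Lemma~\ref{lam} are at most $t_1$. For $t\le t_i$, Lemma~\ref{A}(1) then applies with $D=t_i^3$. Its integral hypothesis follows from Proposition~\ref{echo}(1), the formula for $\phi^{\mathrm w}$, and (A2).

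\step{Step 3: Times $t\le t_2$.}
The phase has $v$-derivative $kJ(t)$. By Lemma~\ref{A}(1) and (A1), each further derivative of the phase or of $g_1$ costs $t_2^C\la J(t)/t$. Each integration by parts therefore gains $t_2^C\la/(|k|t)\le\la^{-\delta/2}$. The integral is negligible.

\step{Step 4: Times $t\ge t_2$.}
By Lemma~\ref{lam}(4), we have $H_\infty\gtrsim\tau_0^{-p-1}$ on the support of $g_1$ for $t\ge t_1$. In this untrapped region, use the angle $\theta$ and the signed frequency $\Omega$ of the Hamiltonian $\frac12v^2+\Phi$. Thus
\[
|\Omega|^{-1}=\frac1{2\pi}\int_\T\big(2(H_\infty+w)\big)^{-1/2}dx .
\]
Jensen's inequality gives $d|\Omega|/dH_\infty\ge1/|\Omega|$. The derivatives of this change of variables and of its inverse are bounded by powers of $\log\la$. With $\tilde E=E+\Phi'$,
\[
\dot\theta=\Omega+\tilde E\,\frac{\pa\theta}{\pa\dot X},\qquad \dot\Omega=\tilde E\,\frac{\pa\Omega}{\pa\dot X},\qquad
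|\pa_x^l\tilde E|\ls t^{-p/5}(\la/t)^{(l-1)_+}\mathbf 1_{t\le\la}.
\]

Let $J_1=J(t_1)$. At time $t_1$, Lemma~\ref{lam} gives $\pa_v\Omega\ge t_1^{-3}J_1$ and $|\pa_v\theta|+|\pa_v\Omega|\le t_1J_1$. The linearized system is a small integrable perturbation of free motion. Therefore
\[
\pa_v\theta(t)\gtrsim t\,t_1^{-3}J_1\qquad\text{for }t\ge t_2 .
\]
In the higher variational equations, a factor $\pa_x^l\tilde E$ comes with at most $l$ derivatives of $\theta$, each growing linearly in $t$. We have $t^l|\pa_x^l\tilde E|\ls t^{1-p/5}\la^{l-1}$. Starting from Lemma~\ref{A}(1) at time $t_1$, induction on $j$ gives
\[
|\pa_v^j\Omega|+t^{-1}|\pa_v^j\theta|\ls t_1^CJ_1\,(t_1^C\la J_1)^{j-1}.
\]

Expand $e^{-ikX}=\sum_lc_{kl}(\Omega)e^{-il\theta}$. Derivatives of $c_{kl}$ cost $t_1|k|$. By nonstationary phase in $\theta$, the terms with $l\ne0$ are negligible unless $|k|/t_1\le|l|\le t_1|k|$. For those terms, each integration by parts in $v$ gains
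\[
\frac{t_1^C(\la+|k|)}{|l|\,t}\ls t_1^{C+1}\big(\la^{-\delta}+t_2^{-1}\big)\le t_1^{-1}.
\]

Only $l=0$ remains. The coefficients $c_{k0}$ are those of the invariant density on an energy curve. For $t\ge\la$, the term $l=0$ is thus the Fourier coefficient of $\cG\circ\Phi$, where
\[
\cG(s)=\iint g_1\,\frac{|\Omega|}{2\pi\sqrt{2(H_\infty+\Phi(0)-s)}}\,dz\,dv,
\]
with $\Omega$ and $H_\infty$ evaluated at time $\la$. Derivatives of the integrand in $s$ decay like $\jb v^{-2}$ and lose only powers of $\log\la$. This gives the bounds on $\cG$.

If $t\le\la$, then $|k|\ge\la^\delta$. In that case both $c_{k0}$ and $\widehat{\cG\circ\Phi}(k)$ are negligible. This also completes the case $t\le t_2$.
\end{proof}

\section{The correction step}\label{s5}
We now reduce the defect while extending the time interval on which it is small. For $\la\ge\la_0$, put
\[
\la_+=\la^{1+\beta},\qquad V=\la^B,\qquad \omega=V^{1-\beta/2},\qquad \epsilon=\la^{-p(1-2\beta)} .
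\]
A triple $(g,E,\cG)$ has \emph{level $\la$} if the following hold:
\begin{itemize}
\item $(g,E)$ is admissible of size $\la$, and $|\cG^{(j)}|\ls\la^C$ for $j\ge1$;
\item $|\pa_t^j\pa_x^lE|+\jb v^q|(v\pa_z)^j\pa_{z,v}^lg|\ls\la^{C(1+l)}\omega^j$;
\item $|\hat R(t,k)|\le\epsilon$ for $\gamma(1-\la^{-1})\le t\le\la^2$.
\end{itemize}
By Proposition~\ref{first}, $(g_0,E_0,\cG_0)$ has level $\la_0$.

\begin{prop}\label{stepP}
Let $B$ be large. From a triple of level $\la$ one can construct a triple $(g_+,E_+,\cG_+)$ of level $\la_+$, with $\|\cG_+'-\cG'\|_{C^M}\le\epsilon^{1/4}$ and
\begin{equation}\label{incr}
\begin{aligned}
|\pa_t^j\pa_x^l(E_+-E)|&\ls\la_+^{-p/4}V^j(\la_+/t)^l\,\mathbf 1_{\gamma/4\le t\le\la_+},\\
|(v\pa_z)^j\pa_z^i\pa_v^l(g_+-g)|&\ls\la_+^{-p/4}V^j(\la_+/\gamma)^i\la_+^l\,\mathbf 1_{V^{1/8}\le|v|\le3V}.
\end{aligned}
\end{equation}
The function $g_+-g$ has zero mean in $z$. The constants in \eqref{incr} depend only on fixed cutoffs and on the orders of differentiation.
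\end{prop}

Call a density \emph{acceptable} if its Fourier coefficients are $\ls\la^C\epsilon V^{-1/500}=\la^{-p+C}$. The new tolerance is $\epsilon^{1+\beta}\ge\epsilon V^{-1/1000}$, so it suffices to make the defect acceptable.

We work on $t\le\la^3$ and with modes $|k|\le\la^C$. Higher modes of the new defect are acceptable by Proposition~\ref{apriori}. Let $\cW(\Lambda)=\{(t,k):t\ge\gamma/8,\ 0<|k|t\le\Lambda\}$.

A function is \emph{slow} if its derivatives $\pa_t^j\pa_{x,v}^l$ are $\ls\la^{C(1+j+l)}\omega^j$, with an extra factor $\jb v^{-q}$ for distributions. By interpolation, if a slow function has size $a\ge V^{-3\kappa}$, these bounds improve by a factor $\la a$. We take $B$ so large that $\la^C\omega/V$ is a negative power of $\la$ for every exponent $C$ that occurs.

\subsection{Fast particles}
Fast particles stream almost freely. They can therefore produce any density of high time frequency.

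\begin{lem}\label{fast}
\begin{enumerate}
\item Suppose that $\cD f=S$, where $S=0$ for $t\le0$ and $f,S$ are supported in $|v|\ge V^{1/8}$. If $e^{ijVt}S$ is slow, and $e^{ijVt}f$ is slow for $-\la^3\le t\le0$, then $e^{ijVt}f$ is slow. The solution operator loses at most $\la^C$ in weighted $C^2_{x,v}$ norms.
\item Let $\hat R$ be supported in $\cW(\Lambda)$, where $\la\le\Lambda\le\la^2$, and let $|\hat R|\le a$. Let $\varsigma(D_t)$ be a smooth cutoff to time frequencies between $\omega_1\gtrsim V^{1/4}$ and $3V$. Define $h$ by $\hat h(k,kt)=\varsigma(D_t)\hat R(t,k)$, so that $\rho[h,0]=\varsigma(D_t)R$. Then
\[
|(v\pa_z)^j\pa_z^i\pa_v^lh|\ls\la^Ca\,V^j(\Lambda/\gamma)^i\Lambda^l\,\mathbf 1_{\la^{-C}\omega_1\le|v|\le3V}.
\]
For $n\ge0$, let $M_n=\int v^{-n}f\,dv$. For $|k|\le\la^C$, the values of $\hat M_n(t,k)$ for the transport of $h$ by $E$ and by the zero field differ by $\ls\la^{C(n+1)}a\,\omega_1^{-n-1/2}$.
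\end{enumerate}
\end{lem}
\begin{proof}
Write $E=-\pa_x\phi$. Since $|E|+|\pa_tE|\ls\la^C$, the energy $\frac12\dot X^2+\phi$ changes by $O(\la^C)$. Hence
\[
|\dot X-v|+|X-z-tv|\ls\la^C/|v|.
\]
Along a characteristic, $\pa_xE=\frac d{dt}(E/\dot X)+O(\la^C/|v|)$. So the linearized flow is a small perturbation of the free one, and is $O(\la^C)$.

Now regard $t$ as a parameter in the flow from time $t$ to time $t-s$. It enters only through the field. By variation of constants, the derivatives $\pa_t^j\pa_{x,v}^l$ of this flow, for $j+l\ge1$, are $\ls\la^{C(j+l)}\omega^j$. Duhamel's formula over $0\le s\le\la^3$ gives (1).

For (2), the mode $h_k(v)$ is $\frac{|k|}{2\pi}\int\hat R(t,k)e^{iktv}dt$ times a cutoff in $kv$. This gives the pointwise bounds. Plancherel's theorem gives $\|h\|_{L^2}\ls\la^Ca$. The difference of the moments is $\ls\la^C\iint|h||v|^{-n-1}$, and Cauchy--Schwarz finishes the proof.
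\end{proof}

\subsection{Proof of Proposition~\ref{stepP}}
\step{Step 1: The stationary part.}
Let $\cG_+$ be the function given by Proposition~\ref{apriori}. Evaluating the defect at $t=\la^2$ shows that the nonzero modes of $(\cG_+-\cG)\circ\Phi$ are $O(\epsilon)$. Since this function is $O(\la^C)$ in $C^2$, its oscillation is $O(\la^C\epsilon^{1/2})$. Interpolating with high derivatives of $\cG_+-\cG$ gives $\|\cG_+'-\cG'\|_{C^M}\le\epsilon^{1/4}$.

Replace $\cG$ by $\cG_+$. For $t\ge\gamma(1-\la^{-1})$, the defect is now $O(\la^C\epsilon)$. By \eqref{stat} and (A2), it is acceptable outside $\cW(\la^{1+\delta})$.

\step{Step 2: High time frequencies.}
Cut off the defect smoothly to $t\ge\gamma(1-\la^{-1})$ and to $\cW(2\la^{1+\delta})$. Do this without changing it on $\cW(\la^{1+\delta})\cap\{t\ge\gamma(1-\la_+^{-1})\}$, and call the result $R^\sharp$.

The function $R^\sharp$ is slow. For particles with $|v|\ls V^{1/2}$, this follows by differentiating $e^{-ikX(t)}$ in time. For the others it follows from Lemma~\ref{fast}(1).

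Apply Lemma~\ref{fast}(2) to $-R^\sharp$, with a cutoff to frequencies between $V^{1/4}$ and $\la^C\omega$, and add the resulting data to $g$. We keep the name $g$. The error is $O(\la^C\epsilon V^{-1/8})$. Up to acceptable terms, the defect is now a real function $S$ with
\[
|\pa_t^j\hat S|\ls\la^C\epsilon V^{j/4},\qquad \operatorname{supp}\hat S\subset\cW(4\la^{1+\delta})\cap\{t\ge\gamma/2\}.
\]

\step{Step 3: The new field.}
Let $b_0^2=\epsilon V^{2+1/8}$. Let $b(t)$ be $b_0$ times a cutoff that equals $1$ on $[\gamma/2,4\la^{1+\delta}]$ and is supported in $[\gamma/4,8\la^{1+\delta}]$. Let $u$ be the projection of $V^2S/(3b_0)$ onto the modes $k\ge1$. Then $|u|\ls\la^Cb_0V^{-1/8}$. Define
\[
\cE=\pa_x^{-1}\big((b+u)e^{ix}\big),\qquad \mathsf e=\cE e^{-iVt}+\text{c.c.},\qquad U=|\cE|^2/V^2,\qquad E_+=E+\mathsf e+\pa_xU .
\]
Since $b_0\le V^{2-\kappa/2}$, the first line of \eqref{incr} holds. The force $\pa_xU$ is there to cancel the ponderomotive force of $\mathsf e$, as we now check. The operator $\cD$ still refers to $E$.

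On $|v|\le4V^{1/2}$, we solve $\cD^2\xi-(\pa_xE)\xi=\mathsf e$ up to a negligible error. We take $\xi=\Xi e^{-iVt}+\text{c.c.}$, where $\Xi$ is a long finite sum
\[
\Xi=-V^{-2}\sum_{j\ge0}\big[V^{-2}(\cD^2-2iV\cD-\pa_xE)\big]^j\cE .
\]
The first $\cD$ applied to $\cE$ costs $\la^CV^{1/2}$, and each later one costs $\la^C\omega$. So $\Xi$ is slow and
\[
\xi=-V^{-2}\mathsf e+O(\la^Cb_0V^{-5/2}).
\]
Put $\upsilon=(2iV^3)^{-1}\cE\,\pa_x\cE\,e^{-2iVt}+\text{c.c.}$ Then
\[
\cD\upsilon=\xi\,\pa_x\mathsf e+\pa_xU+O(\la^Cb_0^2V^{-5/2}).
\]

By Taylor's formula, the map $\Theta=(x+\xi,\ v+\cD\xi+\upsilon)$ transforms the characteristic system of $E_+$ into that of $E$, plus a vector field whose $C^1$ norm is
\begin{equation}\label{noise}
\ls\la^Cb_0^2V^{-5/2}=\la^C\epsilon V^{-3/8}\le\la_+^{-p-6}.
\end{equation}
Also $\|\Theta-\mathrm{id}\|_{C^2}\le\la_+^{-p/4}$. Both $\Theta-\mathrm{id}$ and the error vanish for $t\ge\la_+$. Composing $\Theta$ with the previous change of variables gives (A3) for $E_+$.

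\step{Step 4: The particles already present.}
We claim that
\begin{equation}\label{old}
\rho[g,E_+]-\rho[g,E]=\cR e^{-iVt}+\text{c.c.}+\text{acceptable},\qquad \cR\text{ slow},\quad |\cR|\ls\la^Cb_0/V .
\end{equation}
First let $f$ and $f_+$ be the transports of $g\,\zeta(v/V^{1/2})$ by $E$ and $E_+$. By \eqref{BV} and \eqref{noise}, the difference $f_+\circ\Theta-f$ is acceptable in $L^1$. So the new density is, up to acceptable terms,
\[
\frac1{2\pi}\iint f\,e^{-ik(x+\xi)}\det D\Theta\,dx\,dv .
\]
The terms linear in $\xi$ have the form in \eqref{old}, with an envelope that is slow as in Step 2. The higher terms are $O(\la^Cb_0^2V^{-3})$.

For the rest of $g$, expand by Duhamel's formula and use Lemma~\ref{fast}(1). Since $q\ge20$, the term linear in $\mathsf e$ has a slow envelope of size $\la^Cb_0V^{-5}$. The remainder is $O(\la^Cb_0^2V^{-5})$. This proves \eqref{old}.

\step{Step 5: The beat density of new particles.}
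Let $h$ be obtained from Lemma~\ref{fast}(2) for the density $\cR e^{-iVt}+\text{c.c.}$, where $\cR$ is slow and of size $a\ls\la^Cb_0$. Use a cutoff to frequencies $V+O(V/2)$.

Let $f_1$ be the transport of $h$ by $E$, and let $f_2$ solve $\cD f_2=-\mathsf e\,\pa_vf_1$ with zero data. The transport of $h$ by $E_+$ is $f_1+f_2$, up to $O(\la^Cab_0^2V)$ in $L^1$, which is acceptable. By Lemma~\ref{fast}, $f_1$ oscillates at the frequencies $\pm V$ with slow envelopes. The envelope of its density is $\cR+O(\la^CaV^{-1/2})$.

The function $f_2$ consists of terms at the frequencies $\pm2V$, with slow envelopes and density $O(\la^Cab_0V)$, and of a slow part $\bar f$. In what follows a bar denotes the slow part. Put
\[
\bar M_n=\int v^{-n}\bar f\,dv,\qquad N_n=\overline{\mathsf e\int v^{-n}f_1\,dv}.
\]
Multiplying $\cD\bar f=-\overline{\mathsf e\,\pa_vf_1}$ by $v^{-n}$ and integrating gives
\begin{equation}\label{hier}
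\pa_x\bar M_{n-1}=-\pa_t\bar M_n-n\,(E\bar M_{n+1}+N_{n+1}).
\end{equation}

Write $\preceq$ for a bound up to a factor $\la^{C(n+1)}$. For free transport, $v^{-n}$ acts on the density as the multiplier $(-D_x/D_t)^n$. With Lemma~\ref{fast}(2), this gives $N_n\preceq ab_0V^{-n}$.

Suppose that $\bar M_n\preceq\vartheta V^{-n}$ for all $n\ge1$. Averaging \eqref{hier} in $x$ and integrating in time bounds the mean of $\bar M_n$ by $(\vartheta+ab_0)V^{-n-1}$. Iterating \eqref{hier} bounds its other modes by $(\vartheta+ab_0)V^{-n-2}$, because each iteration gains $\la^C\omega/V$. The hypothesis holds trivially with $\vartheta=ab_0V$. After two rounds it holds with $\vartheta=ab_0/V$.

Iterating \eqref{hier} from $n=1$ now gives, on nonzero modes,
\begin{equation}\label{beat}
\pa_x\bar M_0=-\sum_{n\ge1}n\,(-\pa_t\pa_x^{-1})^{n-1}N_{n+1}+O(\la^Cab_0V^{-3}),
\end{equation}
where the sum is long and finite. In particular,
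\begin{equation}\label{crude}
\bar M_0=O(\la^Cab_0V^{-2}).
\end{equation}

We apply this first to $\cR=(b+u)e^{ix}$, for which the free density is $\pa_x\mathsf e$. In each $N_n$, replacing $f_1$ by its free evolution makes a relative error $\preceq V^{-1/2}$. The free terms have envelopes of time frequency $\ls V^{1/4}$. So only $n=1$ matters in \eqref{beat}, with $N_2\approx-V^{-2}\overline{\mathsf e\,\mathsf e_{xxx}}$. Up to $O(\la^Cb_0^2V^{-5/2})$,
\[
\bar M_0=V^{-2}\,\overline{\mathsf e\,\mathsf e_{xx}-\tfrac12\mathsf e_x^2},\qquad
\pa_x^2U=V^{-2}\,\overline{\mathsf e\,\mathsf e_{xx}+\mathsf e_x^2}.
\]
Therefore, on nonzero modes and up to acceptable terms,
\begin{equation}\label{cancel}
\bar M_0-\pa_x^2U=-\tfrac32V^{-2}\,\overline{\mathsf e_x^2}=-3V^{-2}|b+u|^2=-S-3V^{-2}|u|^2 .
\end{equation}
The last term is $O(\la^C\epsilon V^{-1/8})$. Thus $S$ is cancelled.

\step{Step 6: The remaining oscillations.}
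By \eqref{old} and \eqref{cancel}, the defect is now
\[
\cR_1e^{-iVt}+\cR_2e^{-2iVt}+\text{c.c.}+\text{acceptable}.
\]
The envelopes are slow, are negligible for $t\le\gamma/4$, and satisfy $|\cR_1|\ls\la^Cb_0V^{-1/2}$ and $|\cR_2|\ls\la^Cb_0^2V$.

The current pair is admissible of size $\Lambda=\la^{1+2\delta}$. Apply Proposition~\ref{apriori} to it and to the pair at the end of Step 2. Outside $\cW(\Lambda^{1+\delta})$, the difference of their densities is stationary up to acceptable terms. Convolve this difference in time with a kernel that selects the frequency $jV$. It follows that $\cR_j$ is acceptable outside $\cW(2\Lambda^{1+\delta})$, for $t\le\la^3/2$.

Cut off $\cR_j$ to $\cW(\Lambda^{1+2\delta})$ and cancel it by Lemma~\ref{fast}(2). This reduces both of the bounds above by a factor $\la^CV^{-1/2}$. By \eqref{crude}, the beat of $\mathsf e$ with the data for $\cR_1$ is acceptable. The data for $\cR_2$ have size $\la^Cb_0^2V$, so their whole interaction with $E_+-E$ is acceptable.

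After $2\kappa$ repetitions, both envelopes are acceptable. The size of the pair is then at most $\la^{(1+2\delta)^{2\kappa+2}}\le\la_+$. All the added data have amplitude $\ls\la^Cb_0$, so Lemma~\ref{fast}(2) gives the second line of \eqref{incr}. Finally, $V\le\la_+^{B(1-\beta/2)}$ and $\la_+^2\le\la^3/2$. Hence the new triple has level $\la_+$. \qed

\section{Proof of the main theorem}\label{s6}
We pass to the limit, remove the external charge, and return to the original variables.

\begin{proof}[Proof of Theorem~\ref{T1}]
\step{The limit.}
Fix $(\psi,m)\in\mathcal K$, and apply Proposition~\ref{stepP} with $\la_{n+1}=\la_n^{1+\beta}$. The increments in \eqref{incr} and \eqref{noise} are summable, with constants independent of $n$. So the constants in the definition of a level stay bounded, and one value of $L$ works for all steps.

The triples converge to a limit $(g,E,\cG)$ whose defect vanishes for all $t\ge\gamma$. Since $V^q=\la^{p/10}$, the bounds \eqref{incr} give
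\begin{equation}\label{final}
\|\jb v^q(g-g_0)\|_{C^N}\le\la_0^{-p/10},\qquad \|(E-E_0)(t)\|_{C^{N+1}}\ls(\la_0+t)^{-p/5}.
\end{equation}
Let $s=s(\psi,m)$ be the function $(\cG-\cG_0)\circ\Phi$ minus its mean. It is even, and $\|s\|_{H^M}\to0$ as $L\to\infty$, uniformly on $\mathcal K$. Modulo constants, the function $r$ in \eqref{defect} is
\[
r=(m-1)\cos x+\psi''+m\psi+s .
\]

\step{Removal of the external charge.}
The set $\mathcal K$ is convex, and it is compact in $H^{M-1}\times\R$. Each step of the construction consists of a fixed finite number of operations: transport over a bounded time interval, differentiation, smooth cutoffs, and explicit integrals. These depend continuously on $(\psi,m)$. The convergence is uniform, so $s$ is continuous from $\mathcal K$ to $L^2$.

Write $s=s_1\cos x+s_\perp$, where $s_\perp$ has only modes $|k|\ge2$. The map
\[
(\psi,m)\longmapsto\big(-(\pa_x^2+m)^{-1}s_\perp,\ 1-s_1\big)
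\]
is continuous from $\mathcal K$ to itself. By Schauder's theorem it has a fixed point. There $r$ is constant, so $\pa_xE$ equals $\rho$ minus its mean for all $t\ge\gamma$.

\step{The data and the field.}
Undo the scaling, shift the initial time to $0$, and return to the original frame. The mass is $2\pi$, since $\ga$ and $g-g_0$ have zero mass. So $f$ solves \eqref{VP}.

Undoing the scaling costs only a factor $\la_0^C$. Since $\bar g\gtrsim\jb v^{-q}$ and $\alpha\ll c_0$, the first bound in \eqref{final} gives $g>0$, and hence $f>0$. Before the initial time we have $E_0=0$. Thus \eqref{final} shows that $f(0)$ tends to $\bar g(\cdot-u_*)$ in the norm \eqref{small} as $L\to\infty$. This proves \eqref{small}. The second bound in \eqref{final} gives \eqref{limit}, with $\phi_\infty=\gamma^2(\cos x+\psi)$. This potential is not constant.

\step{The weak limit.}
We use the rescaled variables once more. The function $f-c_0$ is transported from $\cU$. The proof of Lemma~\ref{lam} uses only (A3) and the $C^1$ bounds in (A2), so it applies to the limiting field. Almost every characteristic from $\cU$ therefore has $\tau<\infty$ and stays in a compact part of the untrapped region.

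Since $E+\Phi'=O(t^{-p/5})$, the limits $\Omega_\infty=\lim\Omega(t)$ and $\lim(\theta(t)-t\Omega_\infty)$ exist. The flow preserves area, so the law of $\Omega_\infty$ is absolutely continuous. Expand a test function in Fourier series in $\theta$. The Riemann--Lebesgue lemma shows that $f(t)$ converges weakly-$*$ to a function that is invariant under the flow of $\frac12v^2+\Phi$. Finally, $f\ls\jb v^{-q}$ uniformly in time, with a constant that may depend on $L$. So the densities converge weakly as well, and the limit satisfies Poisson's equation.
\end{proof}

\appendix
\section{Derivatives of characteristics without conjugate points}\label{sA}
Near the hyperbolic point, $J$ grows exponentially. The following bounds are expressed relative to $J$, so this growth causes no loss.

\begin{lem}\label{A}
Suppose that $J>0$ on $(0,t]$. Put $\ell(s)=J(s)/s$, and suppose that $\ell(s)\ls D\,\ell(s')$ for $s\le s'\le t$, where $D\ge1$.
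\begin{enumerate}
\item If $\int_0^ts^l\|\pa_x^lE\|_\infty ds\ls D\la^{l-1}$ for $l\ge2$, then for $s\le t$ and $j\ge1$,
\[
|\pa_v^jX(s)|\ls J(s)\big(D^4\la\,\ell(t)\big)^{j-1},\qquad
|\pa_v^j\dot X(s)|\ls\big(|\dot J(s)|+\ell(s)\big)\big(D^4\la\,\ell(t)\big)^{j-1}.
\]
\item Suppose that $D^{-1}\le t\le D$ and $\int_0^t\|\pa_x^lE\|_\infty ds\ls D$ for $l\ge1$. Parametrize the nearby characteristics by $z=X(0)$ and $x=X(t)$. Then the derivatives of order $j\ge1$ of $v$ and of $X(s)$ with respect to $(z,x)$ are $\ls D^{Cj}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The forward Green function of the Jacobi equation is
\[
G(s,r)=J(s)J(r)\int_r^sJ^{-2}\ls D^2J(s)/\ell(r).
\]
Its derivative in $s$ is $\ls D^2(|\dot J(s)|+\ell(s))/\ell(r)$. Put $\bar\ell=D\,\ell(t)$, so that $\ell\ls\bar\ell$ on $(0,t]$. By induction, the source in the equation for $\pa_v^jX$ is
\[
\ls\sum_{l=2}^j\|\pa_x^lE(r)\|_\infty\,r^l\ell(r)^l\,(D^3\la\bar\ell)^{j-l}.
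\]
Integrating against $G$ and $\pa_sG$ closes the induction.

(2) We have $\pa_xX(s)=J(s)/J(t)\ls D$ and $\pa_zX(s)=J(s)\int_s^tJ^{-2}\ls D^3$, since $\ell(0)=1$. For $r\le s$, the Dirichlet Green function has modulus $J(r)J(s)\int_s^tJ^{-2}\ls D^4$. The higher derivatives of $X$ vanish at both endpoints. Their bounds follow by induction from the differentiated equation. Finally, use $tv=x-z-\int_0^t(t-s)E(s,X(s))\,ds$.
\end{proof}

\end{document}
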